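\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{maintheorem}[subsubsection]{Main Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}

\title[Periodicity of coclass graphs]{Periodicity and growth of the coclass graphs of finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Periodic patterns among the finite $p$-groups of coclass $r$ have been known since the work of du Sautoy and of Eick and Leedham-Green, but for odd $p$ they describe only a part of the coclass graph. We prove Conjecture W of Eick, Leedham-Green, Newman and O'Brien, which describes the rest, for every odd $p$ and every $r$. In particular, the graph is determined by a finite subgraph and two periodicities. We also show that the number of groups of order $p^n$ and coclass $r$ has order of magnitude $p^{(p^r-2p^{r-1}-3)n/4}$, if $p$ is odd and $p^r\notin\{3,5,9\}$. Both proofs treat isomorphism as an equivalence relation on a $p$-adic lattice and study the shape and volume of its classes.
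\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Du Sautoy \cite{dS} derived the first general periodicity theorem for $p$-groups of fixed coclass from the rationality of $p$-adic integrals. Later, Cluckers, in the appendix of \cite{HMR}, and Nguyen \cite{Ng} developed a method for definable equivalence relations whose classes have no canonical representatives. Each class is kept as a subset of a $p$-adic lattice and is studied through its multiballs, which are sets fibred in balls of constant radii. The classes are then counted by integrating a weight that has mass one on each of them.

We apply this way of counting to the isomorphism relation between $p$-groups. The main open problem on coclass graphs asks for isomorphisms between certain trees of groups, and the rationality of a counting series does not provide these. For them we show that, locally, all classes meet a common transversal, and that multiplication by $p$ rescales the relation on it. This gives the isomorphisms of trees. Integrating the weights then gives the number of groups.

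\subsection{}
We first recall the setting; see \cite{LM,DE23}. A group of order $p^n$ and nilpotency class $m$ has coclass $n-m$. The vertices of the graph $\cG(p,r)$ are the isomorphism types of finite $p$-groups of coclass $r$. The parent of $G$ is its quotient by the last nontrivial term of the lower central series, if that quotient still has coclass $r$. We write $\cD(G)$ for the rooted tree formed by $G$ and its descendants.

Let $S$ be an infinite pro-$p$ group of coclass $r$. It is $p$-adic analytic, of dimension $d$ say. Its lower central quotients $S_j=S/\gamma_{\ell+j}(S)$, with $\ell$ fixed and large, form an infinite path in $\cG(p,r)$. The \emph{branch} $\cB_j$ consists of the vertices of $\cD(S_j)$ outside $\cD(S_{j+1})$. The \emph{depth} of a group in $\cB_j$ is its distance to $S_j$, and $\cB_j(k)$ is the part of depth at most $k$. All but finitely many groups of coclass $r$ lie in the branches of finitely many such $S$.

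The first periodicity, due to du Sautoy \cite{dS} and, with period $d$, to Eick and Leedham-Green \cite{EL}, is an isomorphism
\[
\iota:\cB_j(k)\longrightarrow\cB_{j+d}(k)
\]
for $j$ large in terms of $k$. For $p=2$ the branches have bounded depth, so this describes them completely. For odd $p$ their depth is in general unbounded.

Conjecture W of Eick, Leedham-Green, Newman and O'Brien \cite{ELNO} predicts the missing part. For a suitable fixed $k$ and all large $j$, the tree below a group of depth $k+d$ in $\cB_{j+d}$ should be a copy of the tree below a group of depth $k$ in $\cB_j$. The rule matching the two groups should be the same for $j$ and $j+d$, once the pruned branches are identified by $\iota$. The survey \cite[\S4.4]{DE23} lists the proof of this conjecture among the main aims of coclass theory. For $r=1$, a version with $k$ close to $j$ is \cite[Conjecture 1.1]{CDEM}.

\subsection{}
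Partial results were obtained for $r=1$ in \cite{Di10b,DE17,CDEM}, and in \cite{DS} for the \emph{skeleton} groups, the explicit family of groups in each branch that goes back to Leedham-Green and McKay. For $r=1$, Eick, Komma and Saha \cite{EKS} recently enlarged this family and proposed a variation of Conjecture W for it. The closest result to ours is the following.

\begin{thm}[{\cite[Theorem 2.3]{CDEM}}]
Let $r=1$, $p\ge7$ and $p\equiv5\bmod 6$, and number the branches so that the root of $\cB_j$ has order $p^j$. Let $j$ be large and $k=j-2p+8$. For every skeleton group $G$ of depth $k$ in $\cB_{j+d}$ there is a group $G'$ of depth $k-d$ in $\cB_j$ such that $\cD(G)$ and $\cD(G')$, both cut off after $d$ steps, are isomorphic.
\end{thm}

We remove the restrictions on the odd prime, the coclass, the group, its exact depth and the number of steps.

\begin{maintheorem}\label{main}
Let $p$ be odd and let $S$ be an infinite pro-$p$ group of finite coclass and dimension $d$. There are integers $c,j_0,k_0$ such that the following hold for all $j\ge j_0$.
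\begin{enumerate}
\item For $k\le j-c$ there are isomorphisms $\iota:\cB_j(k)\to\cB_{j+d}(k)$, compatible with each other as $k$ varies.
\item For every $k\ge k_0$ there is a map $\nu_{j,k}$ from the groups of depth $k+d$ in $\cB_{j+d}$ to the groups of depth $k$ in $\cB_j$ such that
\[
\cD(G)\cong\cD(\nu_{j,k}(G))\qquad\text{for every }G.
\]
\item These maps can be chosen so that $\nu_{j+d,k}\circ\iota=\iota\circ\nu_{j,k}$ whenever $j\ge k+c$.
\end{enumerate}
\end{maintheorem}

For $r=1$, part (1) is due to Dietrich \cite{Di10a}. Part (2) contains \cite[Conjecture 1.1]{CDEM}. We do not compute the constants.

Take $k=k_0$ and $j$ large. The branch $\cB_{j+d}$ is obtained from the fixed finite tree $\cB_{j+d}(k+d)$ by attaching, at each vertex $G$ of depth $k+d$, the subtree $\cD(\nu_{j,k}(G))$ of $\cB_j$. By (3), only finitely many different attaching rules occur. Hence:

\begin{cor}
Conjecture W holds. The graph $\cG(p,r)$ is determined by a finite subgraph and finitely many maps between finite sets of its vertices.
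\end{cor}

Let $a_{p,r}(n)$ be the number of groups of order $p^n$ and coclass $r$. Du Sautoy \cite{dS} showed that its generating series is rational. We determine its growth.

\begin{thm}\label{count}
Let $p$ be odd and $p^r\notin\{3,5,9\}$. There is $C>1$ such that, for all large $n$,
\[
C^{-1}p^{(p^r-2p^{r-1}-3)n/4}\le a_{p,r}(n)\le C\,p^{(p^r-2p^{r-1}-3)n/4}.
\]
\end{thm}

For groups of maximal class and $p\ge7$ this is $p^{(p-5)n/4}$. The lower bound reflects the known construction of skeleton groups \cite[Chapter 8]{LM}; the point is that it is sharp for the whole graph.

Besides \cite{HMR,Ng}, we use two ideas from elsewhere. Passing to an invariant transversal of an orbit is the principle of slice theorems such as \cite{Lu}, and Halupczok \cite{Ha} analysed trees of $p$-adic sets by rescaling.

Section 2 describes all groups in a branch by bi-affine multiplication laws. Section 3 rescales the resulting equivalence relation and estimates the volumes of its classes. Section 4 states a local form of the Main Theorem and proves our results.

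\section{Groups of fixed coclass}

\subsection{}
From now on $p$ is odd. In \S\ref{s:coclass} we recall the structure theorems that we need. In \S\ref{s:laws} we put coordinates on the descendants of $S_j$, and in \S\ref{s:lin} we study the linear part of the equations that they satisfy.

\subsection{The coclass theorems}\label{s:coclass}

\begin{thm}[\cite{LG,Sh}; see \cite{LM} and {\cite[Chapter 10]{DDMS}}]\label{coclass}
\leavevmode
\begin{enumerate}
\item Every finite $p$-group of coclass $r$ has a normal subgroup of class at most $2$ whose index is bounded in terms of $p$ and $r$.
\item There are finitely many infinite pro-$p$ groups of coclass $r$. Each has an open normal subgroup isomorphic to $\ZZ_p^d$, where $d=(p-1)p^s$ with $0\le s<r$.
\item Choose a lower central quotient of coclass $r$ of each group in (2). All but finitely many groups in $\cG(p,r)$ are descendants of one of these quotients.
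\end{enumerate}
\end{thm}

Fix $S$. Choose $\ell$ so large that $T=\gamma_\ell(S)$ is isomorphic to $\ZZ_p^d$, that $P=S/T$ has coclass $r$, and that $\gamma_\ell(G)$ has class at most $2$ for every $G$ in $\cG(p,r)$. Put $T_m=\gamma_{\ell+m}(S)$, so that $S_j=S/T_j$. We write $T$ additively and let $S$ act on it by conjugation on the left.

We will use the following observation several times.
\begin{itemize}
\item[(U)] Let $L_0\supset L_1\supset\cdots$ be normal subgroups of a finite $p$-group or pro-$p$ group $G$, with $L_{m+1}=[L_m,G]$ of index $p$ in $L_m$ whenever $L_m\ne1$. Then every nontrivial closed normal subgroup $N\subset L_0$ of $G$ is one of the $L_m$.
\end{itemize}
Indeed, if $m$ is maximal with $N\subset L_m$, then $L_m=N[L_m,G]$, and iterating gives $N=L_m$.

By (U), $pT_m=T_{m+d}$, and the $\QQ_pP$-module $V=T\otimes\QQ_p$ is irreducible. Define $T_m$ for negative $m$ by the same rule. Give $V$ the norm with $|v|=p^{-m/d}$ on $T_m\setminus T_{m+1}$. Then $|pv|=|v|/p$.

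We also recall the Baer correspondence. On a finite $p$-group $L$ of class at most $2$, the rule $u+v=uv[u,v]^{-1/2}$ defines an abelian group. The commutator is bi-additive, and $uv=u+v+\frac12[u,v]$. The normal subgroups of $L$ are the ideals for this bracket, and their additive and multiplicative cosets coincide.

\subsection{Bi-affine group laws}\label{s:laws}

A map on a coset $Tg\subset S$ is \emph{affine} if it is affine in the coordinate $t$ of $tg$. A map $S^m\to V$ is \emph{multi-affine} if it is affine in each variable on each coset.

Let $X$ be the space of multi-affine maps $x:S^2\to V$ whose restriction $\beta_x$ to $T\times T$ is bilinear and alternating. Let $Y$ be the space of multi-affine maps $S^3\to V$. Both have finite dimension over $\QQ_p$, and we give them the supremum norm. Let $X_m$ and $Y_m$ be the lattices of maps with values in $T_m$.

An element $x\in X_0$ defines a law $g\circ g'=x(g,g')\,gg'$ on the set $S$. The products $g\circ(g'\circ g'')$ and $(g\circ g')\circ g''$ differ by the element $F(x)(g,g',g'')$ of $T$, where $F(x)=\partial x+Q(x)$ and
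\begin{align*}
\partial x(g,g',g'')&=g\cdot x(g',g'')-x(gg',g'')+x(g,g'g'')-x(g,g'),\\
Q(x)(g,g',g'')&=x_2\big(x(g',g'')\big)-x_1\big(x(g,g')\big).
\end{align*}
Here $x_1$ and $x_2$ are the linear parts of $t\mapsto x(tgg',g'')$ and $t\mapsto x(g,tg'g'')$. So $\partial:X\to Y$ is the differential of group cohomology, and $Q:X\to Y$ is homogeneous quadratic. On $T^3$ we have
\begin{equation}\label{eq:T3}
\partial x=0,\qquad Q(x)(t,t',t'')=\beta_x(t,\beta_x(t',t''))-\beta_x(\beta_x(t,t'),t'').
\end{equation}
Since $p$ is odd, a product which is alternating and associative has vanishing triple products:
\begin{equation}\label{eq:triple}
(ab)c=a(bc)=-(bc)a=-b(ca)=(ca)b=c(ab)=-(ab)c .
\end{equation}

Let $\Gamma$ be the group of bijections $f$ of $S$ which fix $1$, permute the cosets of $T$ by an automorphism of $P$, and are affine on each coset $Tg$, with a linear part $f_g$ that preserves every $T_m$. It is a compact $p$-adic Lie group. Transport of laws by $f$ is given by
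\[
(f\cdot x)(fg,fg')=f_{gg'}\big(x(g,g')\big)+f(gg')\big(f(g)f(g')\big)^{-1}.
\]
This formula defines an action of $\Gamma$ on $X$ by affine isometries. The stabilizer of $0$ is $A=\Aut(S)$.

\begin{prop}\label{param}
Let $n\ge j\ge2d$.
\begin{enumerate}
\item If $x\in X_j$, the law $\circ$ descends to $S/T_n$. It is a group law exactly when $F(x)\in Y_n$. The resulting group $G(x,n)$ lies in $\cD(S_j)$, and for $n>j$ its parent is $G(x,n-1)$.
\item Every group of order $|P|p^n$ in $\cD(S_j)$ is isomorphic to some $G(x,n)$.
\item $G(x,n)\cong G(x',n)$ if and only if $f\cdot x-x'\in X_n$ for some $f\in\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A linear map $T\to T_j$ sends $T_m$ into $T_{m+2}$, because $T_m\subset p^{\lfloor m/d\rfloor}T$ and $j\ge2d$. So the law descends to every $S/T_m$. On $S/T_n$ it is associative exactly when $F(x)\in Y_n$. Its translations are affine on cosets, with linear parts congruent modulo $p$ to those of $S$, so they are bijective. An associative law is therefore a group law. Its identity is $1$, since $1\circ1=1$.

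Write $G=G(x,n)$ and $L_m=T_m/T_n$. The values $x(1,g)$ and $x(g,1)$ lie in $T_n$. Hence, for $t\in T_m$ and $m+2\le n$, we have $t\circ g\equiv tg$ and $g\circ t\equiv gt$ modulo $T_{m+2}$. Thus $G$ acts on $L_m/L_{m+2}$ as $S$ does, and $[L_m,G]L_{m+2}=L_{m+1}$. Downward induction gives $[L_m,G]=L_{m+1}$. Since $G/L_j=S_j$, the subgroup $\gamma_\ell(G)$ lies in $L_0$ and not in $L_1$. By (U) it equals $L_0$. So $\gamma_{\ell+m}(G)=L_m$ for $0\le m\le n$, which proves (1).

(2) Let $G$ be such a group and $L_m=\gamma_{\ell+m}(G)$. Fix an isomorphism $G/L_j\cong S_j$, and give $L=L_0$ the Baer addition. By (U), the $G$-invariant additive subgroups of $L$ are the $L_m$. Moreover $L_{m+1}=IL_m$, where $I$ is the augmentation ideal of $\ZZ G$. As $pL+L_j=L_d$ and $j>d$, we get $pL=L_d$. Applying $I^m$ gives $pL_m=L_{m+d}$.

Lift $T\to T/T_j\cong L/L_j$ to a linear map $\phi:T\to L$. It is onto, since $L_j\subset pL$. For $0\le m\le d$ we have $\phi(T_m)+L_j=L_m$ and $\phi(T_m)\supset pL\supset L_j$, so $\phi(T_m)=L_m$. Multiplying by powers of $p$ extends this to all $m\geq0$. Thus $\phi$ induces an isomorphism $T/T_n\to L$.

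Choose a transversal of $T$ in $S$ containing $1$. For each $g$ in it choose $\hat g\in G$ with the same image in $S_j$, taking $\hat1=1$. Identify $S/T_n$ with $G$ by $tg\mapsto\phi(t)\hat g$. The $L$-coordinate of the product of $\phi(t)\hat g$ and $\phi(t')\hat g'$ is
\[
uvw=u+v+w+\tfrac12[u,v]+\tfrac12[u+v,w],
\]
where $u=\phi(t)$, $v=\hat g\phi(t')\hat g^{-1}$, and $w\in L$ depends only on $g,g'$. This is bi-affine in $(t,t')$, and the law agrees with that of $S$ modulo $T_j$. So it is given by a multi-affine map $S^2\to T_j/T_n$, which is bilinear and alternating on $T\times T$. Since $T$ is free, we can lift its constant, linear and bilinear parts to obtain $x\in X_j$.

(3) If $f\cdot x-x'\in X_n$, then $f$ induces an isomorphism. Conversely, an isomorphism $\theta$ preserves the lower central series. So it preserves each $T_m/T_n$ and induces an automorphism of $P$.

On $T/T_n$ the first law is $t+t'+\beta_x(t,t')$. By \eqref{eq:T3} and \eqref{eq:triple}, it has class at most $2$ and commutator $2\beta_x$. Its Baer addition is therefore the given addition. The same holds for $x'$, so $\theta$ is linear on $T/T_n$.

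The identity $\theta(t\circ g)=\theta(t)\circ\theta(g)$ now shows that $\theta$ is affine on each coset, with linear part preserving the filtration. Lift these affine maps, choosing a linear lift on $T$. Since $n\ge2d$, the lifted linear parts are invertible and preserve $T_0,\dots,T_d$, hence all $T_m$. We obtain $f\in\Gamma$ with $f\cdot x-x'\in X_n$.
\end{proof}

\subsection{The linearized equations}\label{s:lin}

The Lie algebra of $\Gamma$ consists of the maps $\xi:S\to V$ that are affine on each coset and linear on $T$. The derivative of $f\mapsto f\cdot0$ at the identity sends $\xi$ to $-\partial\xi$, where $\partial\xi(g,g')=g\cdot\xi(g')-\xi(gg')+\xi(g)$. Put
\[
B=\partial(\Lie\Gamma),\qquad Z=\ker(\partial:X\to Y),\qquad H=Z/B .
\]
The group $A$ acts linearly on these spaces. We give $H$ the quotient norm.

\begin{lem}\label{coh}
The map $x\mapsto\beta_x$ induces an $A$-equivariant isomorphism $H\cong\Hom_P(\bigwedge^2V,V)$. Every subgroup of $A$ acts semisimply on $H$.
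\end{lem}

\begin{proof}
Restriction embeds the continuous cohomology group $H^2(S,V)$ into $H^2(T,V)^P$, because $|P|$ is invertible on $V$. Coboundaries on $T$ are symmetric. So $\beta_x$ is $P$-equivariant for $x\in Z$, and it vanishes for $x\in B$.

Suppose that $x\in Z$ and $\beta_x=0$. Then $x=\partial\xi$ with $\xi$ continuous. This $\xi$ is linear on $T$, and $\xi(tg)=\xi(t)+\xi(g)-x(t,g)$ is affine in $t$. Hence $x\in B$.

As $H^2(P,V)=0$, the inclusion $T\to V$ extends to a $1$-cocycle $\tau:S\to V$, which is affine on cosets. For $\beta\in\Hom_P(\bigwedge^2V,V)$, the cup product $\beta(\tau(g),g\cdot\tau(g'))$ lies in $Z$ and restricts to $\beta$. This proves the first assertion.

In a subgroup of $A$, the elements acting trivially on $P$ form a subgroup of finite index. They act on $V$ through the division algebra $\End_P(V)$. The algebra that they generate is again a division algebra, so they act semisimply on $V$. In characteristic zero, tensor products of finite-dimensional semisimple representations of any group are semisimple, by a theorem of Chevalley. Semisimplicity also passes up from a subgroup of finite index. The second assertion follows.
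\end{proof}

\section{Rescaled equivalence relations}

\subsection{}
We now bring all branches $\cB_j$ with $j$ in one residue class modulo $d$ into the same lattice. Fix $0\le i<d$ and assume $j\equiv i\bmod d$. We always take $j$ sufficiently large, which is what the constant $j_0$ records. Constants implied by $O$, $\ll$ and $\asymp$ never depend on $j$ or on the depth $k$.

\subsection{Solutions and their classes}

Associate to $(j,k)$ the $p$-adic number $\ve$ and the real number $\rho$ given by
\[
\ve=p^{(j-i)/d},\qquad\rho=p^{-(i+k)/d}.
\]
Note that $|\ve|/\rho\asymp p^{(k-j)/d}$, and that $(j+d,k+d)$ corresponds to $(p\ve,\rho/p)$.

We substitute $x=\ve y$ and put $f\star y=\ve^{-1}\big(f\cdot(\ve y)\big)$. An \emph{$(\ve,\rho)$-solution} is an element $y\in X_i$ with
\[
|\partial y+\ve Q(y)|\le\rho .
\]
Two solutions are \emph{equivalent} if $|f\star y-y'|\le\rho$ for some $f\in\Gamma$. Such an $f$ necessarily has $|f\cdot0|\le|\ve|$.

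By Proposition \ref{param}, the classes are the groups at distance $k$ from $S_j$ in $\cD(S_j)$. Ancestors are obtained by keeping $y$ and enlarging $\rho$. If $y$ is a solution, then every point within $\rho$ of $y$ is an equivalent solution. So is every $f\star y$ that lies in $X_i$, by transport of the law.

\begin{lem}\label{decomp}
Let a compact $p$-adic Lie group act continuously by affine maps on a finite-dimensional normed $\QQ_p$-space. Let $v$ be a point, and let $\mathfrak c$ be a complement to the Lie algebra of its stabilizer. Then $\xi\mapsto\xi v$ is injective on $\mathfrak c$. If $|fv-v|$ is small enough, then $f=e^\xi f'$ with $f'v=v$, $\xi\in\mathfrak c$ and $|\xi|=O(|fv-v|)$.
\end{lem}

\begin{proof}
If $\xi v=0$, then the one-parameter group of $\xi$ fixes $v$. This gives injectivity. The products $e^\xi f'$ with $\xi\in\mathfrak c$ small form an open neighbourhood of the stabilizer. Outside it, $|fv-v|$ is bounded below, by compactness. Inside it, $fv-v=\xi v+O(|\xi|^2)$.
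\end{proof}

Apply this to $\Gamma$ and $0\in X$. For $b\in B$, let $\xi_b\in\mathfrak c$ be the element whose vector field on $X$ takes the value $b$ at $0$, and let $\xi_b'$ be the linear part of that vector field. For bounded $b$ put $\psi_b=\exp(\ve\xi_b)$. Expanding the exponential gives, for bounded $y$,
\begin{equation}\label{eq:exp}
\psi_b\star y=y+b+\ve R(b,y)+O(|\ve|^2),\qquad R(b,y)=\xi_b'\big(y+\tfrac12b\big).
\end{equation}
The polynomial map $R$ does not depend on $\ve$, and $R(0,y)=0$. By Lemma \ref{decomp},
\begin{equation}\label{eq:nf}
|f\cdot0|\le|\ve|\quad\Longrightarrow\quad f=\psi_b\,\alpha\ \text{ with }\alpha\in A,\ b\in B,\ |b|=O(1).
\end{equation}
For $\alpha\in A$ we have $\alpha\star y=\alpha y$.

\subsection{The first periodicity and the depth of a branch}

\begin{prop}\label{first}
There is $c$ with the following property. If $k\le j-c$, then $y\in X_i$ is a solution if and only if $|\partial y|\le\rho$. Two solutions $y,y'$ are equivalent if and only if $y'\in Ay+B+X_{i+k}$.
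\end{prop}

\begin{proof}
For large $c$, the term $\ve Q(y)$ and the terms of \eqref{eq:exp} involving $\ve$ have norm at most $\rho$. The first assertion follows, and so does the ``only if'' part of the second, by \eqref{eq:nf}. Conversely, if $y'-\alpha y-b\in X_{i+k}$, then $|b|\le1$ and $\psi_b\alpha$ gives the equivalence.
\end{proof}

Taking $k=1$, we see that a solution of positive depth represents a group in $\cB_j$ exactly when $y\notin B+X_{i+1}$. None of these conditions involves $j$. So keeping $y$ and replacing $\ve$ by $p\ve$ defines the isomorphisms $\iota$ of Theorem \ref{main}(1).

Consider the compact set
\[
\Omega=(Z\cap X_i)\setminus(B+X_{i+1}).
\]

\begin{lem}\label{depth}
\leavevmode
\begin{enumerate}
\item For $y$ in a fixed neighbourhood of $\Omega$ and any $w\in X$, the inequality $|\partial w+\ve Q(y)|\le\rho$ implies $|\ve|=O(\rho)$.
\item There is $k_0$ such that, if a solution $y$ represents a group of depth $k\ge k_0$ in $\cB_j$, then $|\ve|=O(\rho)$ and $\dist(y,\Omega)=O(\rho)$. In particular, $\cB_j$ has depth at most $j+O(1)$.
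\end{enumerate}
\end{lem}

\begin{proof}
Let $z\in\Omega$. By Lemma \ref{coh}, $\beta_z$ is nonzero and $P$-equivariant, so its values span $V$. If $Q(z)$ vanished on $T^3$, then \eqref{eq:T3} and \eqref{eq:triple} would give $\beta_z(V,V)=0$, a contradiction. By compactness, the norm of $Q(y)|_{T^3}$ is bounded below near $\Omega$. Since $\partial w$ vanishes on $T^3$, (1) follows.

In (2) we have $\dist(y,Z)=O(|\partial y|)=O(\max(\rho,|\ve|))$. For large $j$ and $k$, a nearest point of $Z$ is congruent to $y$ modulo $X_{i+1}$, so it lies in $\Omega$. Now apply (1).
\end{proof}

\subsection{Counting classes by their volumes}

For a subset $E$ of a normed space, write $E(\rho)$ for its closed $\rho$-neighbourhood. Fix Haar measures on our spaces, and put
\[
J_i(\rho)=\int_{h\in H,\ |h|=p^{-i/d}}\frac{dh}{\Vol\big((Ah)(\rho)\big)} .
\]

\begin{prop}\label{weights}
Let $a_{j,k}$ be the number of groups of depth $k$ in $\cB_j$. After enlarging $k_0$, we have $a_{j,k}\ll J_i(\rho)$ for all $k\ge k_0$, and $a_{j,k}\asymp J_i(\rho)$ for $k_0\le k\le j-c$.
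\end{prop}

\begin{proof}
Let $\Sigma$ be the set of solutions outside $B+X_{i+1}$, and let $[y]$ be the class of $y$. As in \cite[\S4]{Ng}, we give each class mass one:
\[
a_{j,k}=\int_\Sigma\frac{dy}{\Vol[y]} .
\]
We may assume $\Sigma\ne\emptyset$, since for $k\le j-c$ the set $\Sigma$ is empty only if $\Omega$ is, and then $J_i=0$. Thus $|\ve|=O(\rho)$.

Choose a complement $Z'$ of $Z$ in $X$ with $|z+z'|=\max(|z|,|z'|)$, and put $m=\dim Z'$. By Lemma \ref{depth}, every $y\in\Sigma$ is $z+z'$ with $z\in\Omega$ and $|z'|=O(\rho)$. If $k\le j-c$, then $\Sigma$ contains all $z+z'$ with $z\in\Omega$ and $|z'|\le\rho$.

The class $[y]$ is the $\rho$-neighbourhood of $(\Gamma\star y)\cap X_i$. By \eqref{eq:exp} and \eqref{eq:nf}, the latter set is at Hausdorff distance $O(\rho)$ from $Az+(B\cap X_i)$. Two sets at Hausdorff distance $O(\rho)$ have $\rho$-neighbourhoods of comparable volume. So, if $h$ is the image of $z$ in $H$,
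\[
\Vol[y]\asymp\rho^m\,\Vol\big((Ah)(\rho)\big).
\]
Integration over $z'$ cancels the factor $\rho^m$. Finally, $\Omega$ maps onto the sphere $|h|=p^{-i/d}$, and its fibres are cosets of $B\cap X_i$.
\end{proof}

\section{Periodicity and growth of the branches}

\subsection{}
Theorem \ref{main} follows from a local statement, which holds at every depth down to the leaves.

\begin{thm}\label{local}
Let $y_0\in\Omega$. There are a decomposition $X=U\oplus W$ and a number $0<\delta\le1/p$ with the following properties, whenever $|\ve|,\rho\le\delta$. Write $\|u+w\|=\max(|u|,|w|)$ for $u\in U$, $w\in W$.
\begin{enumerate}
\item If $\theta\le\delta$, every solution $y$ with $\|y-y_0\|\le\theta$ is equivalent to a solution $y_0+w$ with $w\in W$ and $|w|\le\theta$.
\item Let $w,w'\in W$ have norm at most $\delta$. Then $y_0+w$ is an $(\ve,\rho)$-solution if and only if $y_0+pw$ is a $(p\ve,\rho/p)$-solution. Two $(\ve,\rho)$-solutions $y_0+w$, $y_0+w'$ are equivalent if and only if the $(p\ve,\rho/p)$-solutions $y_0+pw$, $y_0+pw'$ are equivalent.
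\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat each residue $i$ separately. Part (1) was obtained from Proposition \ref{first}.

Cover $\Omega$ by finitely many of the open boxes $\{y:\|y-y_0\|\le\delta/p\}$, where $\delta$ and $\|\cdot\|$ depend on the centre $y_0$. Choose $j_0,k_0$ so large that the following hold for $j\ge j_0$ and $k\ge k_0$.
\begin{itemize}
\item Every solution representing a group of depth $k$ in $\cB_j$ lies in one of the boxes. This is possible by Lemma \ref{depth}.
\item For each of the centres, $|\ve|,\rho\le\delta$, and $|z|\le\rho$ implies $\|z\|\le\delta$.
\end{itemize}

Let $(\ve,\rho)$ correspond to $(j,k)$, and let $G$ have depth $k+d$ in $\cB_{j+d}$. By Theorem \ref{local}(1), $G$ is the class of a $(p\ve,\rho/p)$-solution $y_0+pw$, with $y_0$ one of the centres, $w\in W$ and $|w|\le\delta$. Define $\nu_{j,k}(G)$ to be the class of the $(\ve,\rho)$-solution $y_0+w$. It lies in $\cB_j$, because $w\in X_{i+1}$.

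A descendant of $\nu_{j,k}(G)$ is the class of an $(\ve,\rho')$-solution $y$, with $\rho'\le\rho$, that is equivalent to $y_0+w$ at radius $\rho$. Replacing $y$ by a suitable $f\star y$, we may assume $|y-y_0-w|\le\rho$. Then $\|y-y_0\|\le\delta$. By Theorem \ref{local}(1), the descendant is represented by some $y_0+w'$ with $w'\in W$ and $|w'|\le\delta$. In the same way, every descendant of $G$ is represented by some $y_0+pw'$ with $w'\in W$ and $|w'|\le\delta$.

Match the class of $y_0+w'$ at $(\ve,\rho')$ with the class of $y_0+pw'$ at $(p\ve,\rho'/p)$. By Theorem \ref{local}(2), this is well defined and injective at each radius, and it respects passage to larger radii up to $\rho$. It therefore matches the descendants of $\nu_{j,k}(G)$ bijectively with those of $G$ and preserves parents. This proves (2).

For fixed $k$ and $j\ge k+c$, the classes at $(p\ve,\rho/p)$, as subsets of $X_i$, do not depend on $j$, by Proposition \ref{first}. So we can choose the pair $(y_0,w)$ for each class once, for all such $j$. Since $\iota$ keeps the representing point, (3) follows.
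\end{proof}

Two lemmas are needed for Theorem \ref{local}. In them, implied constants may depend on $y_0$, but not on $\delta$. We shrink $\delta$ finitely many times, starting with a value for which Lemma \ref{depth}(1) applies to all points within $\delta$ of $y_0$.

\subsection{Multiballs with a common base}

Let $h_0\in H$ be the image of $y_0$, and let $A_0$ be its stabilizer in $A$. Choose a complement $\mathfrak a$ of $\Lie A_0$ in $\Lie A$, and put
\[
U=B\oplus\mathfrak ay_0 .
\]
By Lemma \ref{decomp}, $(\eta,b)\mapsto\eta y_0+b$ is an isomorphism $\mathfrak a\times B\to U$.

The subspace $U/B=(\Lie A)h_0$ of $H$ is stable under $A_0$. By Lemma \ref{coh} it has an $A_0$-stable complement. Lift this complement isomorphically to a subspace $W_1$ of $Z$. Let $W_2$ be any complement of $Z$ in $X$, and put $W=W_1\oplus W_2$. Then
\[
X=B\oplus\mathfrak ay_0\oplus W_1\oplus W_2,
\]
and $B\oplus W_1$ is stable under $A_0$. Let $\pi$ be the projection onto $\mathfrak ay_0$.

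For $\alpha\in A_0$ we have $y_0-\alpha y_0\in B$. Put $\kappa(\alpha)=R(y_0-\alpha y_0,\alpha y_0)$. This function is bounded and independent of $\ve$, and $\kappa(1)=0$. For small $\eta\in\mathfrak a$ and $b\in B$, define
\[
f(\alpha,\eta,b)=\psi_{b^*}\,e^\eta\alpha,\qquad b^*=e^\eta(y_0-\alpha y_0)+b\in B .
\]

\begin{lem}\label{expand}
If $\eta$, $b$, $\ve$ and $z\in X$ have norm $O(\delta)$, then, uniformly in $\alpha\in A_0$,
\[
f(\alpha,\eta,b)\star(y_0+z)=y_0+\alpha z+\ve\kappa(\alpha)+\eta y_0+b+O\big(\delta\max(|\eta|,|\ve|)\big).
\]
\end{lem}

\begin{proof}
By \eqref{eq:exp}, the left side is
\[
e^\eta y_0+e^\eta\alpha z+b+\ve R\big(b^*,e^\eta\alpha(y_0+z)\big)+O(|\ve|^2).
\]
Here $e^\eta y_0=y_0+\eta y_0+O(|\eta|^2)$ and $e^\eta\alpha z=\alpha z+O(|\eta|\delta)$. The value of $R$ is $\kappa(\alpha)+O(\delta)$.
\end{proof}

\begin{lem}\label{multiball}
Let $|\ve|,\rho,\theta\le\delta$. If a class meets the box $\|y-y_0\|\le\theta$, then for every $u_0\in U$ with $|u_0|\le\theta$ it contains a point $y_0+u_0+w$ with $w\in W$ and $|w|\le\theta$.
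\end{lem}

\begin{proof}
Let $y_0+u+w$ be a point of the class in the box. By Lemma \ref{depth}(1), $|\ve|=O(\rho)$. If $|u-u_0|\le\rho$, replace $u$ by $u_0$.

Otherwise write $u_0-u=\eta y_0+b$ and apply $f(1,\eta,b)$. By Lemma \ref{expand}, the result is $y_0+u_0+w+z'$ with $z'=O(\delta|u-u_0|)$. For small $\delta$ we have $\|z'\|\le|u-u_0|/p$. So the new point is in the same class and in the box, and its $U$-coordinate is at least $p$ times closer to $u_0$. After finitely many steps we are in the first case.
\end{proof}

Each class is a union of balls of radius $\rho$. So, for $\rho\le\theta$, its part in the box is a union of sets fibred in such balls over the whole ball $|u|\le\theta$ of $U$. In suitable coordinates these are multiballs in the sense of \cite[\S4.2]{Ng}. Their base depends neither on the class nor on $\rho$, so the classes can be compared in the fibre over $u=0$.

\subsection{The equivalence relation in the fibre}

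\begin{proof}[Proof of Theorem \ref{local}]
Part (1) is Lemma \ref{multiball} with $u_0=0$. For (2), let $w,w'\in W$ have norm at most $\delta$. We prove two claims.
\begin{itemize}
\item[(a)] $y_0+w$ is a solution if and only if $|\partial w+\ve Q(y_0)|\le\rho$.
\item[(b)] Two solutions $y_0+w$ and $y_0+w'$ are equivalent if and only if
\[
\dist\big(\alpha w+\ve\kappa(\alpha)-w',\,U\big)\le\rho\qquad\text{for some }\alpha\in A_0 .
\]
\end{itemize}
Both conditions are unchanged when $(w,w',\ve,\rho)$ is replaced by $(pw,pw',p\ve,\rho/p)$. So the claims imply (2).

\medskip
\textbf{Proof of (a).} Since $\partial y_0=0$, being a solution means $|\partial w+\ve Q(y_0+w)|\le\rho$. By Lemma \ref{depth}(1), each of the two inequalities implies $|\ve|=O(\rho)$. Then $\ve Q(y_0+w)-\ve Q(y_0)=O(\rho\delta)$, which has norm at most $\rho$ for small $\delta$. So the inequalities are equivalent.

\medskip
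\textbf{Proof of (b).} We have $|\ve|=O(\rho)$, and so $|\partial w|=O(\rho)$ by (a). As $\partial$ vanishes on $W_1$ and is injective on $W_2$, the $W_2$-component of $w$ is $O(\rho)$. Since $A_0W_1\subset B\oplus W_1$, we obtain
\begin{equation}\label{eq:pi}
\pi\big(\alpha w+\ve\kappa(\alpha)-w'\big)=O(\rho)\qquad\text{for all }\alpha\in A_0 .
\end{equation}

Suppose first that the condition in (b) holds. Choose $\eta\in\mathfrak a$ and $b\in B$ with
\begin{equation}\label{eq:lin}
|\alpha w+\ve\kappa(\alpha)+\eta y_0+b-w'|\le\rho .
\end{equation}
Then $\eta$ and $b$ are $O(\delta)$. Applying $\pi$ and using \eqref{eq:pi} gives $|\eta|=O(\rho)$. The error in Lemma \ref{expand} is therefore $O(\delta\rho)$, hence at most $\rho$. So $f(\alpha,\eta,b)$ carries $y_0+w$ to within $\rho$ of $y_0+w'$.

Conversely, suppose $|f\star(y_0+w)-y_0-w'|\le\rho$. By \eqref{eq:nf}, $f=\psi_{b^*}\alpha'$ with $\alpha'\in A$ and $b^*\in B$ bounded. By \eqref{eq:exp},
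\[
\alpha'y_0+b^*-y_0=O(\delta).
\]
Hence $|\alpha'h_0-h_0|=O(\delta)$. Lemma \ref{decomp} gives $\alpha'=e^\eta\alpha$ with $\alpha\in A_0$, $\eta\in\mathfrak a$ and $|\eta|=O(\delta)$. The element
\[
b=b^*-e^\eta(y_0-\alpha y_0)=(\alpha'y_0+b^*-y_0)+(y_0-e^\eta y_0)
\]
lies in $B$ and is $O(\delta)$. So $f=f(\alpha,\eta,b)$, and Lemma \ref{expand} gives
\[
|\alpha w+\ve\kappa(\alpha)+\eta y_0+b-w'|\le\max\big(\rho,\ O(\delta|\eta|)\big).
\]
Applying $\pi$ and using \eqref{eq:pi}, we find $|\eta|=O(\rho)+O(\delta|\eta|)$. For small $\delta$ this forces $|\eta|=O(\rho)$. Then \eqref{eq:lin} holds, and (b) is proved.
\end{proof}

\subsection{The number of groups}

Put $M=(p-2)p^{r-1}$ and $\lambda=(M-3)/2$. The hypothesis of Theorem \ref{count} says that $M\ge5$. We assume it from now on.

\begin{lem}\label{integral}
For every $S$ of coclass $r$ and every $i$ we have $J_i(\rho)\ll\rho^{-d\lambda}$. For some $S$ and some $i$ we have $J_i(\rho)\gg\rho^{-d\lambda}$.
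\end{lem}

\begin{proof}
Write $d=(p-1)p^s$. Let $\mu$ be the multiplicity of $V$ in $\bigwedge^2V$, and let $e=\dim_{\QQ_p}\End_P(V)$. Then $e$ divides $d$, and $\dim H=e\mu$ by Lemma \ref{coh}.

The image $\overline P$ of $P$ in $\mathrm{GL}(V)$ has a central element of order $p$. Since $V$ is irreducible, this element fixes no nonzero vector. Each primitive $p$-th root of unity is thus an eigenvalue of multiplicity $p^s$ on $V$. On $\bigwedge^2V$ it has multiplicity $((p-2)p^{2s}-p^s)/2$. Therefore
\[
\mu\le\big((p-2)p^s-1\big)/2 .
\]

\medskip
\textbf{Case 1: $s<r-1$ or $e<d$.} If $s<r-1$, then $\dim H\le d(M/3-1)/2\le d\lambda$. If $e<d$, then $\dim H\le d(M-1)/4\le d\lambda$, because $M\ge5$. The set $(Ah)(\rho)$ contains a ball of radius $\rho$, so $J_i(\rho)\ll\rho^{-\dim H}\le\rho^{-d\lambda}$.

\medskip
\textbf{Case 2: $s=r-1$ and $e=d$.} Now $V$ has dimension one over $\End_P(V)$, so $\overline P$ embeds in the multiplicative group of a division algebra. Since $p$ is odd, $\overline P$ is cyclic. Thus $V=K=\QQ_p(\zeta)$ and $\overline P=\langle\zeta\rangle$, with $\zeta$ of order $p^r$. This case does occur, for $S=\ZZ_p[\zeta]\rtimes\langle\zeta\rangle$, which has coclass $r$.

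Let $\sigma_a$ be the automorphism $\zeta\mapsto\zeta^a$ of $K$. As in \cite[Chapter 8]{LM}, a $K$-basis of $H$ is given by the forms
\[
\omega_a(t,t')=\sigma_a(t)\sigma_{1-a}(t')-\sigma_{1-a}(t)\sigma_a(t'),
\]
indexed by the pairs $\{a,1-a\}$ of distinct units modulo $p^r$. Indeed, the products $\sigma_a(t)\sigma_{a'}(t')$ form a $K$-basis of all bilinear maps $K\times K\to K$, and such a product is equivariant exactly when $a+a'=1$. So $\mu=(M-1)/2\ge2$ and $\dim H=d\lambda+d$.

The image of $A$ in $\mathrm{GL}(V)$ has a subgroup of finite index in $K^\times$, so its dimension is at most $d$. Hence an orbit $Ah$ with $|h|\le1$ meets $O(\rho^{-d})$ balls of radius $\rho$, and $\Vol((Ah)(\rho))\ll\rho^{d\lambda}$. The sphere $|h|=p^{-i/d}$ is nonempty for some $i$, and it is open. This gives the lower bound.

For the upper bound, note that $\Delta=1+|P|\End_P(T)$ is an open subgroup of $K^\times$ which acts trivially on $H^2(P,T)$. Its elements therefore extend to automorphisms of $S$. An element $u\in\Delta$ multiplies the coefficient of $\omega_a$ by $u/(\sigma_a(u)\sigma_{1-a}(u))$.

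Write $h=(h_1,\dots,h_\mu)\in K^\mu$, where $h_1$ is the coefficient of $\omega_2$. The character by which $\Delta$ acts on $h_1$ has differential $1-\sigma_2-\sigma_{-1}$. Its eigenvalues are $1-\chi(2)-\chi(-1)$, with $\chi$ a character of $(\ZZ/p^r)^\times$. Each is $-\chi(2)$ or $2-\chi(2)$, so none is zero. The character therefore has open image.

Use the maximum norm on $K^\mu$, with $|p|=1/p$; this changes the volumes by bounded factors. The group $\Delta$ permutes the balls of radius $\rho$. Put $\Delta_0=\Delta\cap\ZZ_p^\times$, which acts by scalars, and $N=\max(1,|h_1|/\rho)$.

The first coordinates of $\Delta h$ meet $\gg N^d$ balls of radius $\rho$ in $K$. Those of a single $\Delta_0$-orbit in $\Delta h$ meet $O(N)$ such balls. So the balls of $H$ that meet $\Delta h$ fall into $\gg N^{d-1}$ orbits under $\Delta_0$. Each of these orbits has $\gg|h_2|/\rho$ elements. Consequently
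\[
\Vol\big((Ah)(\rho)\big)\gg\rho^{\dim H}\,N^{d-1}\,\frac{|h_2|}{\rho}\ \ge\ \rho^{d\lambda}\,|h_1|^{d-1}|h_2| .
\]
Since $K$ has dimension $d\ge2$ over $\QQ_p$, the function $|h_1|^{1-d}|h_2|^{-1}$ is integrable on bounded sets. Hence $J_i(\rho)\ll\rho^{-d\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
By Theorem \ref{coclass}, for large $n$ every group of order $p^n$ and coclass $r$ lies in a branch $\cB_j$, $j\ge j_0$, of one of finitely many $S$. Fix $S$ and put $n'=n-\log_p|P|$. Its contribution is $\sum_{j+k=n'}a_{j,k}$.

We have $\rho^{-d}\asymp p^k$. So Proposition \ref{weights} and Lemma \ref{integral} give $a_{j,k}\ll p^{\lambda k}$ for $k\ge k_0$. For $k<k_0$ the same bound holds, since $a_{j,k}\le|X_i/X_{i+k}|$. By Lemma \ref{depth}, only terms with $k\le n/2+O(1)$ occur. As $\lambda\ge1$, the sum is $O(p^{\lambda n/2})$.

For the lower bound, take $S$ and $i$ as in the second assertion of Lemma \ref{integral}. Let $j\equiv i\bmod d$ be minimal such that $k=n'-j$ satisfies $k\le j-c$. Then $k=n/2-O(1)$, and Proposition \ref{weights} gives $a_{j,k}\gg p^{\lambda n/2}$. Since $\lambda/2=(p^r-2p^{r-1}-3)/4$, the theorem follows.
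\end{proof}

\end{document}
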